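\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage[margin=2.7cm]{geometry}
\usepackage[parfill]{parskip}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lem}[theorem]{Lemma}
\newtheorem{coro}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}
\newcommand\Z{\mathbb Z}
\newcommand\Q{\mathbb Q}
\newcommand\R{\mathbb R}
\newcommand\FF{\mathcal F}
\newcommand\pr{\mathrm{pr}}
\newcommand\sgn{\operatorname{sgn}}
\newcommand\tS{\widetilde\Sigma}

\title{Floer barcodes of surfaces from transverse foliations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We compute the whole Floer barcode of a generic Hamiltonian diffeomorphism of a closed surface from Le Calvez's transverse foliations. Joly attached a barcode to each maximal unlinked set of fixed points. We show that an elementary elimination rule, applied to these barcodes and to twisted versions of them, returns exactly the Floer barcode. The proof rests on a new rigidity property: the two ends of a bar are Nielsen equivalent in the complement of the ends of all longer bars. It follows that the filtered Floer homology of a surface has no torsion, that the barcode of a Hamiltonian homeomorphism does not depend on the coefficient field, and that the Oh--Schwarz spectral invariant is given by a min-max formula over braids of fixed points.
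\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{Goals and motivations}

\textbf{Main question}

Hamiltonian dynamics on a surface can be studied with Floer homology or with Le Calvez's transverse foliations \cite{LC}. The following problem was raised by Joly \cite[Question 1.1]{Jol}, and earlier, for spectral invariants, by Humili\`ere, Le Roux and Seyfaddini \cite{HLS}.

\begin{question}
Can the Floer barcode be computed from transverse foliations?
\end{question}

We give a positive answer for generic Hamiltonian diffeomorphisms of every closed surface. It covers all degrees and allows arbitrary linking between the fixed points.

\textbf{Floer barcodes}

Let $(\Sigma,\omega)$ be a closed connected symplectic surface, $H:S^1\times\Sigma\to\R$ a Hamiltonian and $f$ its time one map. We use the convention $\omega(X_H,\cdot)=-dH$. Let $P$ be the set of capped contractible $1$-periodic orbits. An element $x\in P$ with capping $\bar x$ has an action $A(x)=\int H_t(x(t))\,dt-\int\bar x^*\omega$. If $H$ is non-degenerate, it also has a Conley--Zehnder index $\mu(x)$, normalized to be $-1,0,1$ at the minima, saddles and maxima of a small Morse function. Cappings matter only on the sphere, where the recapping $q$ adds the total area to $A$ and $4$ to $\mu$.

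We call $H$ \emph{generic} if it is non-degenerate, $A$ is injective on $P$, and the numbers $A(x)-A(y)$ with $\mu(x)=\mu(y)+1$ are distinct, up to simultaneous recapping of $x$ and $y$. Small perturbations move the actions of the orbits independently, so generic Hamiltonians are $C^\infty$-dense. For such $H$, each element of $P$ gives exactly one end of a bar of the Floer barcode $B(H)$. We write $(y,x)$ for the bar $(A(y),A(x)]$, whose degree is $\mu(y)$.

\textbf{The barcode of a foliation}

Let $X$ be a finite maximal unlinked set of fixed points and $\FF$ a foliation transverse to a maximal isotopy fixing $X$. Joly considers the graph with vertex set $X$ whose edges are given by the leaves, filtered by $A$. When two components of a sublevel graph merge at a vertex, he pairs this vertex with the higher of their two minima. When two components of a superlevel graph merge at a vertex, he pairs it with the lower of their two maxima. These pairs are the finite bars of a barcode $\beta_X$. In the situations considered below, every other vertex starts one infinite bar.

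Joly proves that $\beta_X$ does not depend on $\FF$, and that it is the Floer barcode for $C^2$-small autonomous Hamiltonians \cite[Theorems 1.3, 1.5 and 1.7]{Jol}. In general $X$ contains only a few of the fixed points. There are many choices of $X$, and their barcodes contradict one another.

\textbf{Earlier work}

For autonomous Hamiltonians in positive genus, \cite{HLS} expresses the spectral invariant $c(H)$ of the fundamental class in terms of unlinked sets, and asks whether the formula holds in general. Connery-Grigg \cite{CG} builds transverse foliations out of Floer cylinders, a theorem that we use in an essential way. He also defines another spectral invariant $c_{im}\geq c$ and computes it in terms of braids. The monotonicity of linking numbers along Floer cylinders underlies braid Floer homology \cite{BGVW} and braid stability \cite{AM,Gru}. Morabito \cite{Mor} uses the analogous property of generating functions to filter their complexes by the linking of pairs of fixed points. None of these works determines which fixed points are paired in the barcode.

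\subsection{Results}

\textbf{Sheets}

Let $k\in\Z$. A finite set of capped orbits is \emph{$k$-unlinked} if it forms a capped braid isotopic to the one traced by points of an embedded disc that turns $k$ times clockwise, with cappings in that disc. It is \emph{$k$-admissible} if moreover its indices lie in $\{2k-1,2k,2k+1\}$. A \emph{$k$-sheet} is a non-empty maximal $k$-admissible set. When $\Sigma$ has positive genus and $k\neq0$, these definitions are applied to the orbits of the lifted isotopy on the universal cover $\tS$, and we speak of \emph{twisted} sheets.

A sheet which is not twisted is a maximal unlinked set of fixed points of $f$, so it has a barcode $\beta_X$. A twisted sheet projects injectively into $P$. It becomes a maximal unlinked set once $\tS$ is closed up to a sphere, and this defines $\beta_X$ (Section \ref{sheets}).

\textbf{The construction}

Start with the collection of all sheets, for all $k$, and repeat the following two operations as long as the first one is possible.
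\begin{enumerate}
\item Among the finite bars of the barcodes $\beta_X$ of the remaining sheets, \emph{select} the shortest one that has not been selected before.
\item \emph{Discard} every sheet that contains exactly one end of this bar.
\end{enumerate}
On the sphere, a bar is selected together with its recappings. No Floer theory enters this procedure.

\textbf{Theorems}

\begin{theorem}\label{main}
Let $H$ be a generic Hamiltonian on a closed surface. Over every field, the finite bars of $B(H)$ are exactly the selected bars. The other elements of $P$ start the infinite bars.
\end{theorem}

The main new ingredient is the following relation between the lengths of the bars and the topology of the orbits.

\begin{theorem}\label{linking}
Let $H$ be generic and let $(y,x)$ be a finite bar of $B(H)$. There is a homotopy of capped loops $(\gamma_s)$ from $x$ to $y$ such that $\gamma_s(t)\neq v(t)$ for all $s,t$ and for every end $v$ of every longer bar, finite or infinite. Moreover $\{x,y\}$ is $k$-unlinked, where $2k$ is the even one of $\mu(x),\mu(y)$.
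\end{theorem}

Here is the idea. Multiplying $x\otimes y$ by the linking number of $x$ and $y$ does not define a chain map on the tensor square of the Floer complex. We show in Section \ref{operator} that a count of solutions on branched double covers of the cylinder corrects it to a filtered chain map with the same diagonal coefficients. Such a map has equal diagonal coefficients at the two ends of a bar.

In higher dimensions, spectral invariants can depend on the coefficients \cite{KS}. On surfaces the whole barcode is independent of them.

\begin{coro}\label{free}
For every Hamiltonian $H$ on a closed surface and all $a<b$ outside its action spectrum, the Floer homology $HF^{(a,b)}_*(H;\Z)$ of contractible orbits is free. The barcode of a Hamiltonian homeomorphism of a closed surface does not depend on the coefficient field.
\end{coro}

Following \cite{CG}, a set of capped orbits is \emph{positive} if the cappings can be chosen so that their graphs in $D^2\times\Sigma$ meet transversely and positively. Let $mp(H)$ be the family of maximal positive sets of orbits of index $1$. Let $\gamma(f)$ be the spectral norm.

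\begin{theorem}\label{spectral}
Let $H$ be a non-degenerate Hamiltonian on a closed surface. Then
$$c(H)=\min_{X\in mp(H)}\ \max_{x\in X}A(x).$$
If $H$ is generic, there is a $0$-sheet $X$ such that every bar of $\beta_X$ is a bar of $B(H)$ and, up to recapping, every infinite bar of $B(H)$ is a bar of $\beta_X$. In particular $\gamma(f)=\max_XA-\min_XA$.
\end{theorem}

The min-max above is Connery-Grigg's formula for $c_{im}$, so $c=c_{im}$. Thus $c(H)$ is determined by the braid of the orbits, their indices and their actions. This is the kind of description sought in \cite{HLS}. The particular formula proposed there for $c$, and Le Calvez's formula for $\gamma$ recorded there, both fail in general (Proposition \ref{counter}).

Theorem \ref{main} concerns diffeomorphisms. The barcode of a Hamiltonian homeomorphism is defined by approximation \cite{LSV}, so it is the limit of the barcodes given by our construction. We do not prove a version of the construction that applies directly to a non-smooth map.

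\section{Preliminaries}

From now on $H$ is generic, unless stated otherwise. Until the end of Section \ref{equality}, barcodes are taken over $\Q$.

\subsection{Floer cylinders and linking numbers}

Fix a regular family $J=(J_t)$ of compatible almost complex structures. A \emph{Floer cylinder} from $x$ to $y$ is a solution of $\partial_su+J_t(\partial_tu-X_H)=0$, not constant in $s$, whose capped loops $u_s$ tend to $x$ at $-\infty$ and to $y$ at $+\infty$. The Floer complex $(C,\partial)$ has basis $P$, and it is defined over $\Z$ by the usual coherent orientations \cite{FH}. We write $\langle\zeta,z\rangle$ for the coefficient of $z$ in a chain $\zeta$.

We use the standard transversality, compactness and gluing theorems for Floer's equation on families of punctured Riemann surfaces \cite{PSS,Sch,MS}. Holomorphic spheres in $\Sigma$ have Chern number at least $2$, so they do not bubble off in the moduli spaces considered below.

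For capped loops with disjoint graphs, let $\ell(x,y)$ be \emph{minus} the intersection number of the graphs of their cappings. In the plane, this is the number of clockwise turns of $x$ around $y$. We extend $\ell$ to $P\times P$ by the rules $\ell(x,x)=\mu(x)/2$ and $\ell(qx,y)=\ell(x,qy)=\ell(x,y)+1$. Distinct points of a $k$-unlinked set have linking number $k$.

Let $u$ be a Floer cylinder from $x$ to $y$ and let $v\in P$. The equation $u(s,t)=v(t)$ has finitely many solutions, all of positive multiplicity. Write $u\cdot v$ for their total multiplicity. For large $s$,
\begin{equation}\label{wind}
u\cdot v=\ell(u_{-s},v)-\ell(u_s,v),\qquad \ell(u_{-s},x)\leq\tfrac12\mu(x),\qquad \ell(u_s,y)\geq\tfrac12\mu(y).
\end{equation}
These are positivity of intersections and the asymptotic winding bounds of \cite{HWZ,Sie}; see \cite{CG} for the present setting. They imply $\ell(x,v)\geq\ell(y,v)$ for every $v\in P$. They also hold on $\tS$, and for the zeros of solutions of linear Cauchy--Riemann equations.

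\begin{lem}\label{signs}
The orbits of odd index can be oriented so that, whenever $\mu(x)=2k+1$ and $\mu(y)=2k-1$, the map $u\mapsto u(0,0)$ is an orientation preserving local diffeomorphism from the space of Floer cylinders from $x$ to $y$ to $\Sigma$.
\end{lem}

\begin{proof}
Deform the asymptotic operator of each such orbit, through non-degenerate operators, to a complex linear one, and use the complex orientation. Consider any Cauchy--Riemann operator on the trivial line bundle over the cylinder with asymptotic indices $2k+1$ and $2k-1$. By \eqref{wind}, a non-zero element of its kernel vanishes nowhere. Since the Fredholm index is $2$, the operator is onto and evaluation at $(0,0)$ is an isomorphism on its kernel. This remains true along a deformation to a complex linear operator, for which the evaluation preserves orientation.
\end{proof}

For generic $p\in\Sigma$, counting cylinders of index $2$ with $u(0,0)=p$ defines a chain map $U_p$ of degree $-2$, the cap product with the point class.

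\begin{lem}\label{cap}
Let $v\in P$ and let $p$ be close enough to $v(0)$. If $w\neq v$ has index $\mu(v)$ or $\mu(v)-1$ and $\langle U_pw,z\rangle\neq0$, then $\ell(z,v)<\ell(w,v)$.
\end{lem}

\begin{proof}
There are finitely many pairs $(w,z)$ to consider. Suppose that $\ell(z,v)=\ell(w,v)$. For index reasons, no capping of $v$ is an end or a breaking orbit of a possibly broken cylinder from $w$ to $z$. By \eqref{wind} these cylinders do not meet $v$. By compactness their slices at $t=0$ miss a neighbourhood of $v(0)$.
\end{proof}

\subsection{Barcodes by cancellation}\label{cancel}

We recall how to reach Barannikov's normal form \cite{Bar} by Gaussian elimination. An \emph{arrow} $w\to z$ is a pair with $\langle\partial w,z\rangle\neq0$, and its \emph{length} is $A(w)-A(z)$. Let $x\to y$ be the shortest arrow and $\lambda$ its coefficient. Replace $y$ by $\lambda^{-1}\partial x$, and each $w\neq x,y$ by
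$$\iota(w)=w-\lambda^{-1}\langle\partial w,y\rangle\,x.$$
Since $x\to y$ is the shortest arrow, this changes each basis vector only by terms of lower action. In the new basis, the complex is the direct sum of the bar $(y,x)$ and of a complex generated by the other points, with differential
\begin{equation}\label{gauss}
\langle\partial'w,z\rangle=\langle\partial w,z\rangle-\lambda^{-1}\langle\partial w,y\rangle\langle\partial x,z\rangle.
\end{equation}
All arrows of $\partial'$ are longer than $x\to y$. The inclusion $\iota$ of the second summand is a chain map. So is the projection $\pr$ onto it, which sends $x$ to $0$, sends $y$ to $y-\lambda^{-1}\partial x$ and fixes the other generators. On the sphere we cancel all recappings of the arrow at once. They do not interact, since their degrees differ by multiples of $4$.

Iterating, we obtain the finite bars $b_j=(y_j,x_j)$, $1\leq j\leq N$, in order of increasing length. We write $(C_j,\partial_j)$ for the complex left after $j$ steps, and $\lambda_j,\iota_j,\pr_j$ for the data of step $j$. The basis $Z_j$ of $C_j$ consists of the ends of the bars longer than $b_j$. We have $Z_0=P$ and $\partial_N=0$. We also obtain a basis $e_w=w+(\text{terms of lower action})$ of $C$ in which $\partial e_{x_j}=\lambda_je_{y_j}$ and all other basis vectors are cycles.

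\section{A chain map that sees linking numbers}\label{operator}

Let $C\otimes C$ be the Floer complex of the product Hamiltonian on $\Sigma\times\Sigma$. On the sphere, this means that $qx\otimes y$ is identified with $x\otimes qy$. Actions and indices add.

\begin{prop}\label{R}
There is a $\Q$-linear chain map $R:C\otimes C\to C\otimes C$ of degree $0$ which does not increase the action and satisfies
$$\langle R(x\otimes y),x\otimes y\rangle=\ell(x,y)$$
whenever $x$ and $y$ have distinct underlying orbits.
\end{prop}

The proof uses a family of four-punctured spheres joining two nodal degenerations, as in the proof of the associativity of quantum cohomology. Letting a node run around the loop is also familiar from string topology \cite{GH}. What matters here is that the whole family carries a flat connection.

\begin{proof}
\textit{Step 1: the domains.} Let $\theta\in S^1=\R/\Z$ and $0<r<1$. Slit two copies of $\R\times S^1$ along $\{0\}\times[\theta-\frac r2,\theta+\frac r2]$ and glue them crosswise. This gives a double cover $\pi:S_{\theta,r}\to\R\times S^1$ with two branch points. The surface $S_{\theta,r}$ is a sphere with four cylindrical ends, each mapped isomorphically by $\pi$. There are two inputs at $s=-\infty$ and two outputs at $s=+\infty$, numbered by the two copies.

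For small $r$, in the coordinate $z=s+i(t-\theta)$, the cover is given by $w^2=z^2+r^2/4$. With $\xi=z+w$ and $\eta=z-w$ this reads
$$\xi\eta=-r^2/4,\qquad \pi=(\xi+\eta)/2.$$
So near $r=0$ the family is the standard smoothing of a node, with gluing parameter running once along a ray. The nodal surface consists of two cylinders joined at $(0,\theta)$. Near $r=1$ the picture is the same, with the node at $(0,\theta+\frac12)$ and with the two outputs exchanged.

We add two collars. For $-1\leq r\leq0$, let $S_{\theta,r}$ be two cylinders, each marked at $(0,\theta)$. For $1\leq r\leq2$, let it be two cylinders marked at $(0,\theta+\frac12)$, with the outputs exchanged.

\textit{Step 2: the equations.} We consider triples $(\theta,r,u)$, where $(\theta,r)\in S^1\times[-1,2]$ and $u:S_{\theta,r}\to\Sigma$ is a finite energy solution of
$$(du-X_K)^{0,1}=0,\qquad K=\pi^*(H_t\,dt)+K'.$$
In the collars we require the pair of values at the marked points to lie in a surface $\Delta_r\subset\Sigma\times\Sigma$. The data are chosen as follows.
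\begin{itemize}
\item Each $\Delta_r$ is the graph of a diffeomorphism close to the identity. The surfaces $\Delta_0$ and $\Delta_1$ are the diagonal, and $\Delta_{-1}=\Delta_2=\Delta'$ is generic. In particular $\Delta'$ contains no point $(x(t),y(t))$ with $x,y\in P$.
\item $K'$ is a small generic $1$-form with values in Hamiltonians, depending on $(\theta,r)$. It vanishes on the ends, near the nodes and necks, and for $r=-1,2$.
\item The almost complex structure depends on the parameters and on the point of the domain. It equals $J_t$ on the ends and for $r=-1,2$. For $r$ close to $0$ or $1$, the flow of $H$ trivializes the flat connection $\pi^*(H_t\,dt)$ near the node or neck. There we take the almost complex structure independent of the point of the domain in this trivialization.
\end{itemize}
Near a node the equation is then the ordinary Cauchy--Riemann equation, so the usual gluing theorem applies.

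\textit{Step 3: the count.} The two parameters compensate for the Euler characteristic $-2$, or for the incidence condition in the collars. Hence the space of triples with input $\mathbf x$ and output $\mathbf y$ has dimension $\mu(\mathbf x)-\mu(\mathbf y)$. Let $Q:C\otimes C\to C\otimes C$ count the spaces of dimension $0$.

A space of dimension $1$ has finitely many points over $r=0$ and $r=1$. By gluing, each of them is the limit of exactly one arc of solutions with $0<r<1$. Gluing at an interior node identifies the determinant lines canonically, so the pieces fit together into an oriented $1$-manifold. Its ends are the solutions broken at a puncture and the solutions over $r=-1$ and $r=2$. Therefore
\begin{equation}\label{homotopy}
\partial Q-Q\partial=\pm V\pm\tau V,
\end{equation}
where $V$ counts the solutions over $r=-1$, and $\tau$ is the chain map exchanging the two factors with the Koszul sign. The two signs depend only on orientation conventions.

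\textit{Step 4: the boundary term.} A solution over $r=-1$ is a Floer cylinder $\mathbf u$ of index $1$ in $\Sigma\times\Sigma$, together with a value $\theta$ such that $\mathbf u(0,\theta)\in\Delta'$. The solutions in one translation class correspond to the intersection points of $\mathbf u$ with $\Delta'$. Up to an overall sign, each is counted with the sign of $\mathbf u$ times the sign of the intersection.

Let $L$ be the diagonal operator that multiplies a generator of $C\otimes C$ by minus the intersection number of its capping with $\Delta'$. The intersection number of $\mathbf u$ with $\Delta'$ is the difference of the values of $L$ at its two ends, so $V=\pm(\partial L-L\partial)$. By \eqref{homotopy}, for a suitable choice of signs,
$$R=L\pm\tau L\pm Q$$
is a chain map. If $x$ and $y$ have distinct underlying orbits, then $L(x\otimes y)=\ell(x,y)\,x\otimes y$, because $\Delta'$ is close to the diagonal. In that case $\tau L$ has no diagonal coefficient at $x\otimes y$.

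\textit{Step 5: the filtration.} Since $\pi^*(H_t\,dt)$ is flat, the energy of a solution is $A(\mathbf x)-A(\mathbf y)$ up to an error that tends to $0$ with $K'$. Only finitely many action differences occur between generators of equal index. So $Q$ does not increase the action when $K'$ is small.

Finally, suppose that solutions with input and output $x\otimes y$ exist along a sequence of data for which $K'$ tends to $0$ and the $\Delta_r$ tend to the diagonal. Their energy tends to $0$, which excludes breaking and bubbling. A subsequence converges to a solution of zero energy on a connected, possibly nodal, surface. Such a solution is horizontal, so it follows a single orbit of $H$. Thus $x$ and $y$ have the same underlying orbit. For small enough perturbations, the diagonal coefficient of $Q$ therefore vanishes at all other generators.
\end{proof}

\section{The linking of the bars}

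\begin{lem}\label{numerical}
For every $j$ and every $v\in Z_j$ we have $\ell(x_j,v)=\ell(y_j,v)$.
\end{lem}

\begin{proof}
Write $x,y,\lambda$ for $x_j,y_j,\lambda_j$. In the basis $(e_w\otimes e_z)$, the map $R$ still does not increase the action and has the same diagonal coefficients. We compare the coefficients of $e_y\otimes e_v$ in
$$\partial R(e_x\otimes e_v)=R\,\partial(e_x\otimes e_v).$$
The only basis vectors whose boundary involves $e_y\otimes e_v$ are $e_x\otimes e_v$ and, if $(v,v')$ is a bar, $e_y\otimes e_{v'}$. That bar is longer than $b_j$, so $A(y)+A(v')>A(x)+A(v)$. Hence $e_y\otimes e_{v'}$ does not occur in $R(e_x\otimes e_v)$, and the left side gives $\lambda\,\ell(x,v)$.

The boundary of $e_x\otimes e_v$ is $\lambda e_y\otimes e_v$, plus a multiple of $e_x\otimes e_{v''}$ if $(v'',v)$ is a bar. In that case $A(x)+A(v'')<A(y)+A(v)$, so this term does not contribute. The right side gives $\lambda\,\ell(y,v)$.
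\end{proof}

Positivity of intersections will turn this numerical statement into a homotopical one.

A \emph{path} is a finite concatenation of Floer cylinders, each run forward or backward. The orbits at the junctions are its \emph{vertices}. It is \emph{direct} if its first and last cylinders are run forward. Given a set $Z$ of orbits, the path is \emph{$Z$-positive} if no vertex is an orbit of $Z$, with any capping, and if $u\cdot v=0$ for every backward cylinder $u$ and every $v\in Z$. The two ends of the path may belong to $Z$.

For $v\in Z$, the function $\ell(\cdot,v)$ does not increase along the interior of a $Z$-positive path, and it drops at each intersection with $v$. If the path is direct and goes from $w$ to $z$, then \eqref{wind} gives
\begin{equation}\label{monotone}
\ell(w,v)\geq\ell(\gamma,v)\geq\ell(z,v)
\end{equation}
for every loop $\gamma$ of the path that is disjoint from $v$. The same holds for lifts to $\tS$.

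\begin{lem}\label{add}
Let $Y$ be $k$-admissible and let $z$ be an orbit distinct from those of $Y$. Suppose that there is a direct $Y$-positive path from some $w\in Y$ to $z$, and that $\ell(z,v)\geq k$ for all $v\in Y$. Then $Y\cup\{z\}$ is $k$-unlinked.
\end{lem}

\begin{proof}
For $v\in Y$ we have $\ell(w,v)\leq k+\frac12$. By \eqref{monotone}, the integer $\ell(\gamma,v)$ equals $k$ all along the path. So the path avoids $Y$, and it moves $z$ to a loop close to $w$ that turns $k$ times clockwise around $w$. Adding such a strand to a braid of $k$ full twists gives again a braid of $k$ full twists.
\end{proof}

\begin{prop}\label{paths}
\begin{enumerate}
\item Every arrow $w\to z$ of $\partial_j$ is realized by a direct $Z_j$-positive path from $w$ to $z$.
\item There is a direct path from $x_j$ to $y_j$, with no vertex in $Z_{j-1}$, whose cylinders satisfy $u\cdot v=0$ for all $v\in Z_{j-1}$. Moreover $\ell(x_j,y_j)=k$, where $2k$ is the even one of $\mu(x_j),\mu(y_j)$.
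\end{enumerate}
\end{prop}

\begin{proof}
The first assertion is clear for $j=0$. Assume it for $j-1$, and apply it to the arrow $x_j\to y_j$. By Lemma \ref{numerical}, the resulting path does not meet any $v\in Z_j$. Now apply \eqref{monotone} with $v=x_j$ and with $v=y_j$. For loops $\gamma,\gamma'$ of the path we get
$$\tfrac12\mu(x_j)\geq\ell(\gamma,x_j)\geq\ell(x_j,y_j)\geq\ell(\gamma',y_j)\geq\tfrac12\mu(y_j).$$
The three middle terms are integers, so they all equal $k$. Hence the interior of the path meets neither $x_j$ nor $y_j$. This proves the second assertion for $j$.

By \eqref{gauss}, an arrow $w\to z$ of $\partial_j$ is either an arrow of $\partial_{j-1}$, or comes from arrows $w\to y_j$ and $x_j\to z$ of $\partial_{j-1}$. In the second case, join the paths of these two arrows by the path from $x_j$ to $y_j$ run backward. The result is direct and $Z_j$-positive.
\end{proof}

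\begin{proof}[Proof of Theorem \ref{linking} over $\Q$]
The path of Proposition \ref{paths}(2) is the required homotopy. It also moves $y$, in the complement of $x$, to a nearby loop that turns $k$ times clockwise around $x$. So $\{x,y\}$ is $k$-unlinked. The same is true of the two ends of a lift of the path to $\tS$.
\end{proof}

\section{The barcode of a sheet}\label{sheets}

\subsection{Sheets that are not twisted}

The $0$-sheets are the capped braids that \cite{CG} calls maximally unlinked relative the Morse range. We use the following result.

\begin{theorem}[{Connery-Grigg \cite[Theorems A and B]{CG}}]\label{foliation}
Let $X$ be a $0$-sheet of a non-degenerate Hamiltonian on a closed surface, with a regular $J$. The curves $s\mapsto u(s,0)$, where $u$ runs over the Floer cylinders between points of $X$ up to translation, are exactly the regular leaves of a foliation $\FF_X$ with singular set $\{x(0):x\in X\}$. This foliation is of Morse type. It is positively transverse to an isotopy from the identity to the time one map that fixes the singular set.
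\end{theorem}

In particular that isotopy is maximal. By \cite[Theorem 1.5]{Jol}, the barcode $\beta_X$ can be computed from $\FF_X$ or from any other transverse foliation.

On the sphere, compose the isotopy with the loop of $k$ counterclockwise rotations. This identifies orbits and Floer cylinders, lowers $\mu$ by $2k$ and $\ell$ by $k$, and shifts $A$ by a constant. It turns $k$-sheets into $0$-sheets. So the above applies to every sheet on the sphere.

By \eqref{wind}, no leaf of $\FF_X$ ends at a point of index $2k+1$, and none starts at a point of index $2k-1$. These points are the sources and the sinks. A point of index $2k$ is an end of finitely many leaves, so it is a saddle. By regularity, no leaf joins two saddles.

\subsection{Twisted sheets}

Suppose that $\Sigma$ has positive genus and that $k\neq0$. Two lifts of the same orbit have linking number $0$, since the lifts of a capping have disjoint graphs. So a $k$-admissible set $X$ projects injectively into $P$. When we speak of bars, of $\partial_j$ or of the sets $Z_j$, we identify $X$ with its projection. Linking numbers with points of $X$ are computed in $\tS$ unless stated otherwise. Orbits that link are a bounded distance apart, so there are finitely many twisted sheets up to deck transformations, and each is finite.

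\begin{lem}\label{lift}
Let $\tilde w\neq\tilde z$ be points of a twisted sheet, with projections $w,z$. For any $\{w,z\}$-positive path from $w$ to $z$, the lift that starts at $\tilde w$ ends at $\tilde z$.
\end{lem}

\begin{proof}
Suppose it ends at $g\tilde z$, for a deck transformation $g\neq1$. Along the lift, $\ell(\cdot,\tilde z)$ goes from $k$ to $0$ and $\ell(\cdot,g\tilde w)$ goes from $0$ to $k$. Neither can increase, which contradicts $k\neq0$.
\end{proof}

\textbf{Closing the plane.} Let $X$ be a twisted $k$-sheet. Lift a metric of constant curvature to $\tS$, and let $B_\rho$ be the ball of large radius $\rho$ around a point of $X$. Multiply the lift of $H$ by a function which equals $1$ on $B_\rho$, is supported inside $B_{\rho+2}$ and has gradient at most $1$. The trajectories of the new isotopy have length bounded independently of $\rho$.

Embed $B_{\rho+2}$ as a round cap in a sphere, preserving area. On the complementary cap, take a rotation invariant Hamiltonian which vanishes near the boundary. Choose it so that the clockwise rotation number of the parallels, seen from $B_\rho$, goes monotonically from $0$ to $k-\frac12\sgn k$ at the pole. Finally, make the Hamiltonian non-degenerate by a small perturbation away from $B_\rho$ and from the pole. We call the result a \emph{closing} of $X$.

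Let $\infty$ be the pole, with $q^k$ times the constant capping. Then $\ell(v,\infty)=k$ exactly when $v$ is capped in the complement of the pole. We have $\mu(\infty)=2k+\sgn k$. The action $A(\infty)$ has the sign of $k$, and its absolute value is at least the area of $B_\rho$.

\begin{lem}
For large $\rho$, the set $X^+=X\cup\{\infty\}$ is a $k$-sheet of the closing.
\end{lem}

\begin{proof}
Deforming the braid of $X$ to a rigid rotation around the polar axis shows that $X^+$ is $k$-admissible. Suppose that $X^+\cup\{v\}$ is also $k$-admissible. Then $v$ is capped in the complement of the pole and links $X$ exactly $k$ times. The orbits in the added cap link $X$ fewer than $|k|$ times. So $v$ has bounded length, lies in $B_\rho$, and is a lifted orbit of $H$.

Take an isotopy from the braid of $X^+\cup\{v\}$ to a rigid rotation. Composing with rotations, we may keep the strand $\infty$ fixed. Hence the planar braid of $X\cup\{v\}$ is a power of the full twist, and the linking numbers show that it is $k$-unlinked. This contradicts the maximality of $X$.
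\end{proof}

We define $\beta_X=\beta_{X^+}$. Since $A(\infty)$ is the largest or the smallest action in $X^+$, the point $\infty$ starts an infinite bar. So all finite bars have their ends in $X$. For a sheet that is not twisted we put $X^+=X$.

\subsection{The complex of a sheet}

Let $\FF_X$ be the foliation of Theorem \ref{foliation}, taken on the closing if $X$ is twisted. On the closing we use a regular almost complex structure which equals the lift of $J$ on $B_\rho$. Let $M(X)$ be the Morse complex of $\FF_X$, with basis $X^+$ and filtration $A$. We orient the sinks as points and the sources by the surface.

This complex has the following \emph{graph property}. Its differential from saddles to sinks is the incidence matrix of a connected oriented graph whose vertices are the sinks and whose edges are the saddles. The transpose of its differential from sources to saddles is likewise the incidence matrix of a connected graph on the sources. A cancellation \eqref{gauss} contracts an edge of one graph and deletes it from the other. It also preserves homology, so both graphs stay connected. The graph property therefore survives cancellations, and all entries remain in $\{0,\pm1\}$.

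\begin{prop}\label{complex}
Let $X$ be a sheet, with $\rho$ large if $X$ is twisted.
\begin{enumerate}
\item The bars of $M(X)$ are those of $\beta_X$.
\item For suitable orientations of the saddles, the entries of $M(X)$ between points of $X$ are those of $\partial$, up to an overall sign in each degree.
\item Let $v$ be an orbit distinct from those of $X$, lying in $B_\rho$ if $X$ is twisted. Then $\ell(\cdot,v)$ does not increase along the leaves of $\FF_X$ and is not constant on $X^+$.
\end{enumerate}
\end{prop}

\begin{proof}
1. The bars of a filtered incidence matrix are given by the merging rule that defines $\beta_X$. Joly's sublevel graphs also contain sources, but these do not merge components, because the frontier of a repulsive basin is connected. The same holds for superlevel graphs and sinks. See \cite[Section 7.2]{Jol}.

2. Suppose first that $X$ is not twisted. By Theorem \ref{foliation}, both differentials count the same cylinders. Let $u_1$ enter a saddle and let $u_2$ leave it. The broken cylinder $(u_1,u_2)$ is an end of the family of cylinders of index $2$ that fills the quadrant between them. By Lemma \ref{signs} this family is oriented by $\Sigma$. So the product of the signs of $u_1$ and $u_2$ is given, up to a universal sign, by the side of $u_1$ on which the quadrant lies. This is the sign rule of the Morse complex.

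Now let $X$ be twisted. By Lemma \ref{lift}, the cylinders in $\Sigma$ between points of the projection of $X$ correspond to the cylinders in $\tS$ between points of $X$. It remains to see that every cylinder $u$ between points of $X$, in $\tS$ or in the closing, stays in $B_\rho$. This is a standard crossing energy argument, compare \cite{Ush}.

There are $d,\hbar>0$, depending only on $H$ and $J$, such that $u$ spends energy at least $\hbar$ in each shell $B_{r+d}\setminus B_r\subset B_\rho$ far from $X$ that it crosses. Otherwise the mean value inequality makes $\partial_su$ uniformly small wherever $u$ is well inside the shell. Every loop $u_s$ meeting the middle of the shell is then close to a periodic orbit. The orbits are isolated, so by continuity $u_s$ stays close to that orbit for all $s$, which is absurd. As the energy of $u$ is at most $\max_XA-\min_XA$, it crosses a bounded number of disjoint shells.

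3. Monotonicity follows from \eqref{wind}. The point $v(0)$ lies on a regular leaf, and $\ell(\cdot,v)$ drops strictly along the corresponding cylinder.
\end{proof}

We fix $\rho$ so large that $B_\rho$ contains all orbits linking $X$, and that arrows involving $\infty$ are longer than any action difference within $X$. The finite bars of $M(X)$ then depend only on its entries between points of $X$. So they do not depend on the closing.

\section{Equality with the Floer barcode}\label{equality}

Recall that $b_1,\dots,b_N$ are the finite Floer bars. We say that a sheet $X$ \emph{survives step $j$} if none of $b_1,\dots,b_j$ has exactly one end in $X$. We put $X_j=X\cap Z_j$. We first show that a surviving sheet computes a block of $\partial_j$, and then that enough sheets survive.

\subsection{Surviving sheets}

\begin{lem}\label{survive}
Let $X$ be a $k$-sheet that survives step $j$.
\begin{enumerate}
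\item[(a)] If $j\geq1$ and $b_j$ is disjoint from $X$, then $y_j$ is not a vertex of any direct $Z_j$-positive path between distinct points of $X_j$.
\item[(b)] The bars $b_i\subset X$ with $i\leq j$ are the first bars cancelled in $M(X)$ by the procedure of Section \ref{cancel}. The entries of the remaining complex $M_j(X)$ between points of $X$ are those of $\partial_j$, with the signs of Proposition \ref{complex}(2).
\item[(c)] No orbit $v\in Z_j$ distinct from those of $X$ satisfies $\ell(w,v)=k$ for all $w\in X_j$. If $X$ is twisted, this applies to every lift of $v$.
\end{enumerate}
\end{lem}

\begin{proof}
We argue by induction on $j$. For $j=0$, assertion (b) is Proposition \ref{complex}(2).

(a) Consider such a path from $w$ to $z$. If $X$ is twisted, lift it by Lemma \ref{lift}. For $v\in X_j=X_{j-1}$, inequality \eqref{monotone} gives
$$k+\tfrac12\geq\ell(w,v)\geq\ell(y_j,v)\geq\ell(z,v)\geq k-\tfrac12.$$
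So $\ell(y_j,v)=k$ for all $v\in X_{j-1}$, which contradicts (c) for $j-1$.

(b) If $b_j\subset X$, it is the shortest arrow of $M_{j-1}(X)$, and \eqref{gauss} changes the entries of both complexes in the same way. Suppose that $b_j$ is disjoint from $X$. If \eqref{gauss} changed an entry between points $w,z$ of $X_j$, the proof of Proposition \ref{paths} would give a direct $Z_j$-positive path from $w$ to $z$ through $y_j$. This is excluded by (a).

(c) Suppose that $v$ is such an orbit, and consider $h=\ell(\cdot,v)$ on $X^+$. The complex $M_j(X)$ has a sink and a source, so $X_j$ is not empty. In the twisted case it follows that $v$ lies in $B_\rho$, and $h(\infty)=k$. Thus $h=k$ on all generators of $M_j(X)$.

By Proposition \ref{paths}(2), and Lemma \ref{lift} in the twisted case, $h$ takes the same value at the two ends of each $b_i\subset X$ with $i\leq j$. By Proposition \ref{complex}(3) and \eqref{gauss}, it does not increase along the arrows of any $M_i(X)$ with $i\leq j$. When a sink $y_i$ is cancelled, the graph property gives an arrow from $x_i$ to another sink $y'$, and $h(y')\leq h(x_i)=h(y_i)$. So the minimum of $h$ over the remaining sinks never changes. Likewise, its maximum over the remaining sources never changes.

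Both therefore equal $k$ already in $M(X)$. Every saddle is reached by a leaf from a source and is joined by a leaf to a sink, so $h=k$ on $X^+$. This contradicts Proposition \ref{complex}(3).
\end{proof}

\subsection{Existence of surviving sheets}

\begin{prop}\label{exist}
Let $Y\subset Z_j$ be a $k$-admissible set containing an orbit of odd index. Then $Y$ is contained in a $k$-sheet that survives step $j$.
\end{prop}

\begin{proof}
The case $j=0$ is clear, and we argue by induction. Enlarge $Y$ so that it is maximal among the $k$-admissible subsets of $Z_j$. Let $X\supset Y$ be a $k$-sheet surviving step $j-1$. By maximality, $X_j=Y$.

Suppose that $b_j$ has exactly one end $a$ in $X$, so that $X_{j-1}=Y\cup\{a\}$. Let $a'$ be the other end, lifted along the path of $b_j$ if $X$ is twisted. By Proposition \ref{paths}(2),
\begin{equation}\label{other}
\ell(a',v)=\ell(a,v)=k\qquad\text{for all }v\in Y.
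\end{equation}
If $|\mu(a')-2k|\leq1$, then also $\ell(a',a)=k$, which contradicts Lemma \ref{survive}(c) for $j-1$. Hence $\mu(a')=2k\pm2$. Reversing time transposes the complexes and exchanges these two possibilities. So we assume that $a$ is a sink and that $\mu(a')=2k-2$. We will find another sink that can be added to $Y$.

\textit{Claim.} There are a saddle or source $w\in Y$ and a chain $\zeta\in C_{j-1}$ of degree $2k-1$ such that
$$\langle\zeta,a\rangle\neq0,\qquad\langle\partial_{j-1}\zeta,a'\rangle=0,$$
and every point in the support of $\zeta$ is the end of a direct $Z_{j-1}$-positive path from $w$.

Let us first conclude from the claim. Since $a\to a'$ is an arrow of $\partial_{j-1}$, the support of $\zeta$ contains a point $z\neq a$ with an arrow $z\to a'$. We have $z\in Z_j$. If $X$ is twisted, apply Lemma \ref{lift} to the path that goes from $w$ to $z$, then to $a'$, and then back along $b_j$ to $a$. Its lift passes through the chosen lift of $a'$, and it defines a lift of $z$. If the projection of $z$ belongs to $Y$, so does this lift, by Lemma \ref{lift} again.

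In all cases \eqref{monotone} and \eqref{other} give $\ell(z,v)\geq k$ for all $v\in Y$. Since $\ell(z,z)=k-\frac12$, we have $z\notin Y$. By Lemma \ref{add}, the set $Y\cup\{z\}$ is $k$-admissible. This contradicts the maximality of $Y$.

It remains to prove the claim.

\textit{Case 1: $M_{j-1}(X)$ has a sink other than $a$.} By the graph property, there is a saddle $w\in Y$ with an arrow $w\to a$. Take $\zeta=\partial_{j-1}w$, and use Lemma \ref{survive}(b) and Proposition \ref{paths}(1).

\textit{Case 2: $a$ is the only sink of $M_{j-1}(X)$.} Then $\infty$, if present, is not a sink. Moreover $Y$ has no sink, so it contains a source $w$. Choose a generic point $p$ so close to $w(0)$ that Lemma \ref{cap} applies with $v=w$, and that $p$ lies on a leaf of $\FF_X$ from $w$ to a sink. Put
$$\zeta_0=U_pw,\qquad\zeta_i=\pr_i\,\zeta_{i-1},\qquad\zeta=\zeta_{j-1}.$$
The map $\pr_i$ replaces $y_i$ by targets of arrows from $x_i$. So, as in Proposition \ref{paths}, every point in the support of $\zeta_i$ is the end of a direct $Z_i$-positive path from $w$.

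Consider the sum of the coefficients of $\zeta_i$ on the sinks of $X_i$. For $i=0$ it is positive: the leaf through $p$ contributes, and all contributions are $+1$ by Lemma \ref{signs}. It does not change for $i\leq j-1$. Indeed, if $b_i\subset X$ and $y_i$ is a sink, then the part of $\pr_i(y_i)$ in $X$ is another sink with coefficient $1$, by the graph property. If $b_i$ is disjoint from $X$, a change is excluded by Lemma \ref{survive}(a). Hence $\langle\zeta,a\rangle>0$.

For the last condition we use linking numbers in $\Sigma$. We have $\ell(\cdot,w)\leq k$ on the support of $\partial w$. By Lemma \ref{cap}, we get $\ell(\cdot,w)<k$ on the support of $\partial\zeta_0=U_p\partial w$. By Lemma \ref{numerical} and \eqref{monotone}, the chain maps $\pr_i$ preserve this condition, so it holds for $\partial_{j-1}\zeta$. On the other hand, the path from $w$ to $a$ gives $\ell(w,a)\geq\ell(a,a)=k-\frac12$. Thus $\ell(a',w)=\ell(a,w)\geq k$, and $a'$ does not occur in $\partial_{j-1}\zeta$.
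\end{proof}

\subsection{Proof of the main theorem}

\begin{proof}[Proof of Theorem \ref{main}]
Suppose that the first $j$ selected bars are $b_1,\dots,b_j$. The remaining sheets are then those that survive step $j$. Let $X$ be one of them. By Proposition \ref{complex}(1) and Lemma \ref{survive}(b), the finite bars of $\beta_X$ not yet selected are those of $M_j(X)$. The shortest of them, if there is one, is an arrow of $M_j(X)$ between points of $X$, and hence an arrow of $\partial_j$. So if $j=N$ the construction stops, and if $j<N$ no candidate is shorter than $b_{j+1}$.

Let $j<N$. By Theorem \ref{linking} over $\Q$, the ends of $b_{j+1}$, lifted along its path in the twisted case, form a $k$-admissible subset of $Z_j$ for some $k$. One of them has odd index. By Proposition \ref{exist} they lie in a sheet $X$ that survives step $j$. Then $b_{j+1}$ is the shortest arrow of $M_j(X)$, so it is a bar of $\beta_X$. By genericity it is the next selected bar. This proves the theorem over $\Q$.

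We have also seen that $\lambda_{j+1}$ is, up to sign, an entry of $M_j(X)$. By the graph property it equals $\pm1$. All cancellations of Section \ref{cancel} can therefore be done over $\Z$. The filtered integral Floer complex is thus a direct sum of complexes $\Z$ and $\Z\xrightarrow{\pm1}\Z$, one for each bar. It follows that the barcode is the same over every field.
\end{proof}

This also completes the proof of Theorem \ref{linking} over every field.

\begin{proof}[Proof of Corollary \ref{free}]
For generic $H$, the splitting above shows that $HF_*^{(a,b)}(H;\Z)$ is free. For arbitrary $H$, this group is that of a nearby generic Hamiltonian. The barcode of a Hamiltonian homeomorphism is a limit of barcodes of generic Hamiltonians \cite{LSV}, and these do not depend on the field.
\end{proof}

\section{Spectral invariants}

\subsection{The min-max formula}

\begin{proof}[Proof of Theorem \ref{spectral}]
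Both sides of the formula are continuous under $C^2$-small perturbations of a non-degenerate Hamiltonian, so we assume that $H$ is generic. Let $g$ be the genus of $\Sigma$. The set $Z_N$ has $1,2g,1$ points of index $-1,0,1$. Its point $m$ of index $1$ satisfies $A(m)=c(H)$.

We start with the second assertion. By Proposition \ref{exist}, some $0$-sheet $X$ containing $m$ survives step $N$. By Lemma \ref{survive}(b), the finite bars of $\beta_X$ are Floer bars and $M_N(X)$ has zero differential. So $X_N$ has $2g+2$ points, which are all the points of $Z_N$ of index $-1,0,1$. The maximum and the minimum of $A$ on $X$ start the infinite bars of degrees $1$ and $-1$, and their difference is $\gamma(f)$.

By \cite[Theorem C]{CG}, every element of $mp(H)$ is the support of a cycle representing the fundamental class modulo $2$. Since $c(H)$ does not depend on the field, it is at most the min-max. For the converse, put $\sigma_N=m$ and $\sigma_{j-1}=\iota_j\sigma_j$, and let $S_j$ be the support of $\sigma_j$. The cycle $\sigma_0$ represents a non-zero multiple of the fundamental class. We show that $S_0\in mp(H)$ and that $\max_{S_0}A=A(m)$.

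\textit{The set $S_0$ is positive.} We use descending induction on $j$. Either $S_{j-1}=S_j$, or $S_{j-1}=S_j\cup\{x_j\}$ and $\partial_{j-1}$ has an arrow $w\to y_j$ with $w\in S_j$. In the second case $A(x_j)<A(w)$, so the maximal action does not change. Follow the path of this arrow, and then the path of $b_j$ backward. This is a $Z_j$-positive path from $w$ to $x_j$.

Let $w'$ be a loop near the start of this path. By \eqref{wind}, $w'$ turns $n\geq0$ times counterclockwise around $w$. Push the capping of $w$ off itself by a small section modelled on $z\mapsto z^n$. This gives a capping of $w'$ that meets the cappings of $S_j$ positively. Extend it by the rest of the path, and extend the cappings of $S_j$ by constant cylinders. All new intersections have positive multiplicity, so a small perturbation makes them transverse and positive. Hence $S_{j-1}$ is positive.

\textit{The set $S_0$ is maximal.} Suppose that $v\notin S_0$ has index $1$ and that $S_0\cup\{v\}$ is positive. Then $\ell(\cdot,v)\leq0$ on $S_0$. By Lemma \ref{cap}, for $p$ close to $v(0)$ we have $\ell(\cdot,v)<0$ on the support of $U_p\sigma_0$.

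Consider Floer's equation on a plane with one input. Choose the Hamiltonian term so that the capping of $v$ is a horizontal solution, and generic away from the graph of this solution. Counting rigid solutions gives a cocycle $\kappa$ of degree $-1$ that is non-zero on the point class \cite{PSS}. So $\kappa(U_p\sigma_0)\neq0$. A solution with input $z$ has intersection number $\ell(z,v)$ with the horizontal solution. By positivity of intersections, $\kappa(z)=0$ whenever $\ell(z,v)<0$. This is a contradiction.
\end{proof}

\subsection{Why some unlinked sets must be discarded}

In \cite{HLS}, an unlinked set is called \emph{negative} if the tangent directions at its points are fixed or turn clockwise. The invariant $\mathcal N(H)$ is the infimum, over maximal negative unlinked sets, of the supremum of the action. The authors prove that $\mathcal N=c$ for autonomous Hamiltonians and ask whether this always holds. They also record Le Calvez's conjecture that $\gamma$ is the infimum of the oscillation of $A$ over maximal unlinked sets. Theorem \ref{spectral} gives one inequality of that conjecture for generic $H$. The following elementary example shows that neither equality holds in general.

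\begin{prop}\label{counter}
On every closed surface of positive genus, there is a Hamiltonian $H$ with $\mathcal N(H)<c(H)$ which has a maximal unlinked set $X$ satisfying $\sup_XA-\inf_XA<\gamma(f)$.
\end{prop}

\begin{proof}
After rescaling $\omega$, take disjoint discs $D_1,D_2$ of area $3$. On each of them, let $a$ be the area enclosed by a concentric circle. A radial Hamiltonian $h(a)$ turns this circle $h'(a)$ times counterclockwise, and its periodic orbits have action $h-ah'$.

Let $H_0$ vanish outside the discs and be radial and monotone in each of them, with $|h'|<1$. In $D_1$ it goes from $1$ at the centre to $0$ for $a\geq2$. In $D_2$ it goes from $-2$ at the centre to $0$. All its fixed points are constant orbits, so $c(H_0)=1$ and $c(-H_0)=2$ by \cite[Theorem 1]{HLS}.

Add a radial function on $D_1$ which is constant for $a\leq2$ and zero for $a\geq2+\epsilon$. In between, let its slope lie in $(0,1]$ and equal $1$ on a smaller band. Choose a point $z$ inside this band and a small disc around $z$, also inside the band. Compose the isotopy with a radial twist supported in this disc, whose clockwise rotation number lies in $[0,2]$ and equals $2$ near $z$. The resulting Hamiltonian $H$ is uniformly $O(\epsilon)$-close to $H_0$. Hence $c(H)=1+O(\epsilon)$ and $\gamma(f)=3+O(\epsilon)$.

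The point $z$ is fixed, and it links every fixed point of $\{a\leq2\}\subset D_1$. All other fixed points have action in $[-2-O(\epsilon),0]$. So a maximal unlinked set containing $z$ has oscillation at most $2+O(\epsilon)$. The tangent directions at $z$ make one clockwise turn in total. Thus $z$ belongs to a maximal negative unlinked set, and $\mathcal N(H)\leq0$.
\end{proof}

\begin{thebibliography}{99}
\bibitem{AM} M. R. R. Alves and M. Meiwes, \emph{Braid stability and the Hofer metric}, arXiv:2112.11351.
\bibitem{Bar} S. Barannikov, \emph{The framed Morse complex and its invariants}, Adv. Soviet Math. 21 (1994).
\bibitem{BGVW} J. B. van den Berg, R. Ghrist, R. Vandervorst and W. W\'ojcik, \emph{Braid Floer homology}, J. Differential Equations 259 (2015).
\bibitem{CG} D. Connery-Grigg, \emph{Hamiltonian Floer theory on surfaces: linking, positively transverse foliations and spectral invariants}, arXiv:2102.11231.
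\bibitem{FH} A. Floer and H. Hofer, \emph{Coherent orientations for periodic orbit problems in symplectic geometry}, Math. Z. 212 (1993).
\bibitem{GH} M. Goresky and N. Hingston, \emph{Loop products and closed geodesics}, Duke Math. J. 150 (2009).
\bibitem{Gru} N. Grunder, \emph{Braid stability and a Floer theory of braid isotopies}, arXiv:2609.34961.
\bibitem{HWZ} H. Hofer, K. Wysocki and E. Zehnder, \emph{Properties of pseudo-holomorphic curves in symplectisations II}, Geom. Funct. Anal. 5 (1995).
\bibitem{HLS} V. Humili\`ere, F. Le Roux and S. Seyfaddini, \emph{Towards a dynamical interpretation of Hamiltonian spectral invariants on surfaces}, Geom. Topol. 20 (2016); arXiv:1502.03834.
\bibitem{Jol} B. Joly, \emph{Barcodes for Hamiltonian homeomorphisms of surfaces}, arXiv:2112.03733.
\bibitem{KS} Y. Kawamoto and E. Shelukhin, \emph{Spectral invariants over the integers}, arXiv:2310.19033.
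\bibitem{LC} P. Le Calvez, \emph{Une version feuillet\'ee \'equivariante du th\'eor\`eme de translation de Brouwer}, Publ. Math. IH\'ES 102 (2005).
\bibitem{LSV} F. Le Roux, S. Seyfaddini and C. Viterbo, \emph{Barcodes and area-preserving homeomorphisms}, Geom. Topol. 25 (2021).
\bibitem{MS} D. McDuff and D. Salamon, \emph{$J$-holomorphic curves and symplectic topology}, second edition, Amer. Math. Soc., 2012.
\bibitem{Mor} F. Morabito, \emph{Hamiltonian braids via generating functions}, preprint.
\bibitem{PSS} S. Piunikhin, D. Salamon and M. Schwarz, \emph{Symplectic Floer--Donaldson theory and quantum cohomology}, in Contact and symplectic geometry, Cambridge Univ. Press, 1996.
\bibitem{Sch} M. Schwarz, \emph{On the action spectrum for closed symplectically aspherical manifolds}, Pacific J. Math. 193 (2000).
\bibitem{Sie} R. Siefring, \emph{Relative asymptotic behavior of pseudoholomorphic half-cylinders}, Comm. Pure Appl. Math. 61 (2008).
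\bibitem{Ush} M. Usher, \emph{Floer homology in disk bundles and symplectically twisted geodesic flows}, J. Mod. Dyn. 3 (2009).
\end{thebibliography}

\end{document}
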